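# The copy complexity of spectrum estimation with single-copy measurements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Estimating the spectrum of a $d$-dimensional quantum state to a small constant accuracy with adaptive single-copy measurements takes $\Theta\big(d^3/(\log^4 d\,\log\log d)\big)$ copies. The lower bound improves the previous one by a factor $d/\log\log d$. The upper bound disproves a conjecture of Bakshi, Singh and Tan. Both proofs pass through gateways, in the spirit of Assiotis and Miclo–Patie, between discrete samples and Gaussian matrices.

## 1. Introduction

An *adaptive single-copy* (or *unentangled*) algorithm measures copies of an unknown state $\rho$ on $\mathbb C^d$ one at a time. Each measurement is an arbitrary POVM that may depend on earlier outcomes. Let $\mathcal N(d,\varepsilon)$ be the least number of copies with which such an algorithm estimates the sorted spectrum of every $\rho$ to total variation distance $\varepsilon$, with probability at least $2/3$. Put
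$$R(d,\varepsilon)=d^3\min\{(\varepsilon\log d)^{-4},(\varepsilon\log d)^{-2}\}.$$

**Previous results.** Full tomography in this model takes $\Theta(d^3/\varepsilon^2)$ copies [CHLLS]. Pelecanos, Tan, Tang and Wright [PTTW] showed that the spectrum is cheaper. The best upper bound is $\mathcal N=O(R)$, due to Bakshi, Singh and Tan [BST], who conjecture that it is "optimal among all algorithms using possibly adaptive unentangled measurements".

The best lower bound we know of is Wang's $\Omega(R/d)$ [W]. It holds for arbitrary entangled measurements and is tight for them [BST]. So at constant accuracy the exponent of $d$ was only known to lie between 2 and 3. Fanizza, O'Donnell and Wadhwa [FOW] also raise the single-copy lower bound as an open problem.

**Theorem 1.** There are absolute constants $c,C,\varepsilon_0,d_0>0$ such that for $d\ge d_0$ and $0<\varepsilon\le\varepsilon_0$:

* **(a)** if $\varepsilon\ge(\log d)^{-1/10000}$, then $\mathcal N(d,\varepsilon)\le C\,R(d,\varepsilon)/\log\log d$;
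* **(b)** for every such $\varepsilon\in(0,\varepsilon_0]$, $\ \mathcal N(d,\varepsilon)\ge c\,R(d,\varepsilon)/\log\log d$.

In the range of (a), and in particular for every fixed $\varepsilon\le\varepsilon_0$,
$$\mathcal N(d,\varepsilon)=\Theta\!\left(\frac{d^3}{\varepsilon^4\log^4d\,\log\log d}\right).$$

Thus the conjecture is false, but it is correct up to a factor $\log\log d$ at every small accuracy. For $\varepsilon$ below the range of (a), that factor remains undetermined.

**Method.** Assiotis [A], extending Miclo and Patie [MP], showed that a discrete model and the Laguerre matrix process are linked by exact Markov kernels in both directions, with no scaling limit. In particular, his Poisson kernel followed by his Gamma kernel is the Laguerre process at time one: $\Lambda\Lambda^*=Q_1$. We apply this idea to quantum measurements.

Section 2 proves a matrix version of $\Lambda\Lambda^*=Q_1$ in which the Poisson step is a measurement. It turns copies into Gaussian matrix observations. Because the noise is Gaussian, the algorithm of Section 3 can reuse it as part of a random filter. Section 4 gives a gateway in the opposite direction, simulating any single-copy algorithm from Gaussian observations. Sections 5–7 prove the lower bound in that Gaussian model.

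Removing large eigenvalues first and then matching moments follows [PTTW, BST], and classically [HJW]. Adaptive filtering was used for moments of fixed order by Liu [Liu]. Lower bounds by moment matching appear in [HJW, FOW, W].

**Conventions.** We write $\|\cdot\|,\|\cdot\|_2,\|\cdot\|_1$ for the operator, Frobenius and trace norms. The letters $c,C$ denote positive absolute constants, and $d$ is large. "W.h.p." means with probability $1-d^{-\Omega(1)}$.

We use the Jackson kernel $J_r(\omega)\propto(\sin(r\omega/2)/\sin(\omega/2))^6$, normalized as a probability density on $[-\pi,\pi]$. It is an even trigonometric polynomial of degree less than $3r$, and
$$J_r\le Cr,\qquad J_r\ge cr\ \text{ on }[0,1/r],\qquad \int|\omega|^jJ_r\le Cr^{-j}\quad(j\le3).\tag{1}$$

## 2. From copies to Gaussian matrices

Let $F$ be a known $d\times m$ matrix, $X=F^*\rho F$ and $\tau=\operatorname{tr}X$. Let $\gamma$ be the standard complex Gaussian measure on $\mathbb C^m$. Fix $n>0$ and an integer $N\ge m$.

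Take a Poisson number of copies with mean $n\|F\|^2$. Measure each with the POVM $\|F\|^{-2}Fgg^*F^*\gamma(dg)$, completed by a null outcome. Let $g_1,\dots,g_J$ be the non-null outcomes. If $J\le N$, append $N-J$ independent samples from $\gamma$, and put $W=\sum_{j\le N}g_jg_j^*$.

**Lemma 2.** The law of $W$ is within total variation distance $\mathbb P(J>N)$ of the law of $(M+G)(M+G)^*$. Here $G$ is an $m\times N$ standard complex Gaussian matrix and $M=(\sqrt{nX},0)$.

The latter is the Laguerre process at time one, started from $nX$, with $\beta=N-m+1$ in the notation of [A].

*Proof.* We may assume $\tau>0$. Then $J$ is Poisson with mean $n\tau$, and the non-null outcomes are independent with law $\tau^{-1}g^*Xg\,\gamma(dg)$. For $A\succeq0$ put $u(A)=\tau^{-1}\operatorname{tr}X(I+A)^{-1}$. For $j\le N$,
$$\mathbb E[e^{-\operatorname{tr}AW}\mid J=j]=\det(I+A)^{-N}u(A)^j .$$
The Laplace transform of $(M+G)(M+G)^*$ is $\det(I+A)^{-N}e^{n\tau(u(A)-1)}$.

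The law of $M+G$ has density $e^{-n\tau+2\Re\operatorname{tr}M^*G}$ with respect to that of $G$. Averaging over a global phase turns this into $\sum_je^{-n\tau}|\operatorname{tr}M^*G|^{2j}/j!^2$. So the law of $(M+G)(M+G)^*$ is a Poisson$(n\tau)$ mixture of probability laws that do not depend on $n$. Comparing powers of $n$, its $j$th component is the law of $W$ given $J=j$, for every $j\le N$. ∎

**Corollary 3.** Suppose $d^{1-o(1)}\le m\le d$, $\operatorname{tr}X\le2$, $m\|F\|^2\le16d$ and $T=d^{-1+o(1)}$. From $O(d/T^2)$ copies in expectation one can produce a matrix
$$Y=X+T(Z+\mathcal E),$$
where, on an enlarged probability space, $Z$ has independent $\mathcal{CN}(0,1/m)$ entries and w.h.p. $\|\mathcal E\|\le d^{-1/5}+C\|X\|^{1/2}$.

*Proof.* Take $N=\lceil32m/T^2\rceil=d^{3+o(1)}$ and $n=\sqrt{2mN}/T\le N/4$. W.h.p. $J\le N$, so we may couple $W=nX+GG^*+MG^*+GM^*$. The last two terms have norm $O(\sqrt{nm\|X\|})$ w.h.p.

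Let $H$ be a GUE matrix with entries of variance one. Take independent $a_i^2\sim\mathrm{Gamma}(N-i+1)$ and $b_i^2\sim\mathrm{Gamma}(m-i)$, with $b_0=0$. By [DE], $GG^*$ has the eigenvalue law of the tridiagonal matrix with diagonal $a_i^2+b_{i-1}^2$ and off-diagonal $a_ib_i$. For $H$, the model has standard normal diagonal and off-diagonal $b_i$.

Use the same $b_i$ in both models, and conjugate both by the same Haar unitary. Entrywise tail bounds for the tridiagonal difference give, w.h.p.,
$$\|GG^*-NI-\sqrt NH\|\le C\sqrt N\,m^{1/4}.$$
Draw an independent copy $H'$ of $H$ and output $Y=(W-NI+i\sqrt NH')/n$. The claim holds with $Z=(H+iH')/\sqrt{2m}$. ∎

## 3. The algorithm: proof of Theorem 1(a)

Padding with zeros, assume $d$ is a power of 4. It suffices to achieve $\ell^1$ error $O(\varepsilon)$ for $(\log d)^{-1/5000}\le\varepsilon\le\varepsilon_0$. Set
$$\alpha=\tfrac1{100},\qquad L=\lfloor\tfrac1{10}\log\log d\rfloor,\qquad m_\ell=4^{-\ell}d,\qquad T_*=\frac{L(\varepsilon\log d)^2}{d},$$
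$$T_\ell=\max\{T_*,(1-\alpha/2)^\ell T_*/\varepsilon\},\qquad\theta_\ell=\frac{\alpha}{T_\ell},\qquad S_\ell=\frac12\sum_{j=\ell}^{L-1}\theta_j,\qquad S=S_0.$$
We have $T_\ell=T_*$ for $\ell\ge L/2$, and $4^L\le(\log d)^{0.14}$. Hence
$$S\asymp\frac d{(\varepsilon\log d)^2},\qquad m_LT_*\to\infty,\qquad S\le m_L,\qquad 4S^2\le\theta_0m_L.\tag2$$

The algorithm calls Corollary 3 at most $L+1$ times, always with $T\ge T_*$. Its expected cost is therefore
$$O(Ld/T_*^2)=O\big(d^3/(L(\varepsilon\log d)^4)\big).$$
Aborting at 100 times this bound costs at most $0.01$ in success probability.

For $A\succeq0$ define
$$r_s(x)=\frac{sx}{1+sx},\qquad\psi_A(s)=\operatorname{tr}r_s(A).$$
On $s\ge0$, the function $\psi_A$ is nondecreasing and $(\operatorname{tr}A)$-Lipschitz. One call at noise level $T$ will reveal $\psi$ for $s\lesssim1/T$. Each adaptive round extends this range additively. So $L$ rounds reach $s\asymp L/T_*$, whereas averaging $L$ calls would only reach $\sqrt L/T_*$.

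### 3.1 Removing large eigenvalues

Apply Corollary 3 with $F=I$ and $T=T_*$. The Hermitian part $\hat\rho$ of the output satisfies $\|\hat\rho-\rho\|\le CT_*\le T_0/4$ w.h.p. Let $P$ project onto the eigenvalues of $\hat\rho$ above $T_0/2$. Put $F_0=I-P$ and $X_0=F_0\rho F_0$.

Then $\operatorname{rank}P\le4/T_0$ and $\|X_0\|\le T_0$. Since $P$ commutes with $\hat\rho$,
$$\|\rho-P\hat\rho P-X_0\|_1\le3\operatorname{rank}(P)\|\hat\rho-\rho\|=O(\varepsilon).$$
By Lidskii's inequality, it suffices to estimate the spectrum of $X_0$ to $\ell^1$ error $O(\varepsilon)$. We then merge it with the spectrum of $P\hat\rho P$ and keep the $d$ largest values.

### 3.2 The filters

We construct $d\times m_\ell$ matrices $F_\ell$ such that, with $X_\ell=F_\ell^*\rho F_\ell$, w.h.p.
$$\|X_\ell\|\le T_\ell,\quad\operatorname{tr}X_\ell\le1+\ell/L,\quad\|F_\ell\|_2^2\le(1+\ell/L)d,\quad\|F_\ell\|\le4\cdot2^\ell.\tag3$$
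The algorithm aborts if the last condition fails. These bounds hold for $\ell=0$.

Fix $\ell<L$ and condition on a past satisfying (3). Write $X,T,\theta,m$ for $X_\ell,T_\ell,\theta_\ell,m_\ell$. Let $m'=m/4$ and $b=(1+4\alpha^2)^{-1}$.

Obtain $Y=X+T(Z+\mathcal E)$ from Corollary 3. Draw $m\times m'$ matrices $U$ and $Z'$ with independent $\mathcal{CN}(0,1/m')$ and $\mathcal{CN}(0,1/m)$ entries respectively. W.h.p. $\|U\|\le4$. Set
$$V=\sqrt b\,\Big[U-\theta\big(YU+TZ'(16I-U^*U)^{1/2}\big)\Big],\qquad F_{\ell+1}=F_\ell V.$$

Given $U$, the matrix $ZU+Z'(16I-U^*U)^{1/2}$ has independent $\mathcal{CN}(0,4/m')$ entries. So it equals $2U'$ for an independent copy $U'$ of $U$ (draw $U'$ afresh if $\|U\|>4$). Therefore, w.h.p.,
$$\|V-V^\circ\|\le d^{-1/5},\qquad V^\circ=\sqrt b\,[(I-\theta X)U-2\alpha U'].\tag4$$
The columns of $V^\circ$ are independent with law $\mathcal{CN}(0,v(X)/m')$, where
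$$v(x)=1-b(2\theta x-\theta^2x^2).$$
Put $g(x)=xv(x)$. On $[0,T]$ we have $0\le v\le1$ and $0\le g\le(1-\alpha)T$.

For a fixed matrix $A$, the Gaussian norm bound of [BBvH] and Gaussian concentration give, w.h.p.,
$$\|AU\|\le(1+o(1))\|A\|+\|A\|_2/\sqrt{m'},\qquad\|AU\|_2\le(1+d^{-1/5})\|A\|_2 .$$
Apply these with $A=g(X)^{1/2}$ and with $A=F_\ell v(X)^{1/2}$, and use (2) and (4). The first inequality gives
$$\|X_{\ell+1}\|\le(1-\alpha+o(1))T,\qquad\|F_{\ell+1}\|\le(4+2\sqrt2+o(1))2^\ell.$$
The second gives the two remaining bounds in (3). So (3) holds for $\ell+1$.

### 3.3 Two estimates for one round

**Lemma 4.** W.h.p., $|\operatorname{tr}\varphi(Y)-\operatorname{tr}\varphi(X)|\le d^{7/8}$ for all $\varphi$ holomorphic and bounded by 1 on $\{|x|\le7T\}$.

*Proof.* The $k$th Taylor coefficient of $\varphi$ has modulus at most $(7T)^{-k}$. W.h.p. both $Y$ and $X+TZ$ have norm at most $5T$. So replacing $Y$ by $X+TZ$ costs $O(m\|\mathcal E\|)=O(d^{4/5})$, and the terms with $k>\sqrt m$ are negligible.

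Phase invariance of $Z$ gives $\mathbb E\operatorname{tr}(X+TZ)^k=\operatorname{tr}X^k$. For $k\le\sqrt m$, the Gaussian Poincaré inequality bounds the variance by $Ck^2T^2\,\mathbb E\|X+TZ\|^{2k-2}\le Ck^2(5T)^{2k}$. Thus
$$\mathbb E\sum_{k\le\sqrt m}(7T)^{-k}\,|\operatorname{tr}(X+TZ)^k-\operatorname{tr}X^k|=O(1).$$
Markov's inequality finishes the proof. ∎

**Lemma 5.** Let $X'=X_{\ell+1}$. W.h.p., for all $t\in[0,S]$,
$$\psi_{X'}(t)=\psi_{g(X)}\big(t(1-\psi_{X'}(t)/m')\big)+O(d^{7/8}).$$

*Proof.* This is the Marchenko–Pastur equation, and we follow the usual leave-one-out argument. Since $tT=d^{o(1)}$ at most, replacing $V$ by $V^\circ$ changes $\psi_{X'}$ by at most $d^{4/5+o(1)}$. So we may replace $X'$ by $A=\sum_{j\le m'}y_jy_j^*$, where the $y_j$ are the columns of $X^{1/2}V^\circ$. They are independent $\mathcal{CN}(0,B/m')$ vectors, with $B=g(X)$.

Let $\mathcal R=(I+tA)^{-1}$, and let $\mathcal R_j$ be the same matrix with $y_j$ omitted. Put $e_j=ty_j^*\mathcal R_jy_j$, $e=\mathbb Ee_j$ and $\bar{\mathcal R}=(I+tB/(1+e))^{-1}$.

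For $D\in\{I,\bar{\mathcal R}\}$, both $ty_j^*D\mathcal R_jy_j$ and $\frac t{m'}\operatorname{tr}BD\mathcal R$ are within $d^{-1/2+o(1)}$ of $\frac t{m'}\mathbb E\operatorname{tr}BD\mathcal R$ in $L^2$. This follows from the variance formula for Gaussian quadratic forms, the bound $\|\mathcal R-\mathcal R_j\|_1\le1$, and the Efron–Stein inequality.

Now use $\mathcal Ry_j=\mathcal R_jy_j/(1+e_j)$. Up to $L^1$ errors $d^{1/2+o(1)}$,
$$\psi_A(t)=\sum_j\frac{e_j}{1+e_j}\approx\frac{m'e}{1+e},$$
$$\psi_A(t)-\psi_B\Big(\frac t{1+e}\Big)=\operatorname{tr}(\bar{\mathcal R}-\mathcal R)=\sum_j\frac{ty_j^*\bar{\mathcal R}\mathcal R_jy_j}{1+e_j}-\frac{t\operatorname{tr}B\bar{\mathcal R}\mathcal R}{1+e}\approx0.$$
Since $t\le m'$ and $\psi_B$ is 2-Lipschitz, the equation holds for each $t$ with $L^1$ error $d^{1/2+o(1)}$. W.h.p. both sides are $O(1)$-Lipschitz in $t$. Apply Markov's inequality and a union bound on a grid of spacing $d^{7/8}$. ∎

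### 3.4 Undoing the filters

Assume the events above hold in all rounds. Call a function *admissible* if it is nondecreasing, 2-Lipschitz and zero at 0. By backward induction we compute admissible functions $\hat\psi_\ell$ such that
$$|\hat\psi_\ell-\psi_{X_\ell}|\le\eta_\ell:=C_1^{L-\ell}d^{7/8}\quad\text{on }[0,S_\ell],$$
where $C_1$ is a large constant. The case $\ell=L$ is trivial, since $S_L=0$. In the inductive step it suffices to estimate each value $\psi_X(s)$ within $O(\eta_{\ell+1})$. Fitting an admissible function to these estimates at most doubles the error.

If $s\le1/(8T)$, apply Lemma 4 to $r_s$, which is bounded by 7 on $\{|x|\le7T\}$.

If $s>1/(8T)$, put
$$x_0=-1/s,\qquad s'=-1/g(x_0)=s/v(x_0),\qquad a=s'g'(x_0)/s.$$
Since $\theta/s<0.08$, we have $s/2\le s'\le s-\theta$. On the disc $|x|\le10T$ we have $|g'-1|\le1/2$. So $0<a<2$, and $|g(x)-g(x_0)|\ge|x-x_0|/2$ on this disc.

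In $\varphi_s=r_s-a\,r_{s'}\circ g$ the poles at $x_0$ cancel, so $\varphi_s$ is holomorphic on the disc. On its boundary $s|x-x_0|\ge1/4$, so $|\varphi_s|\le C$ throughout. We have
$$\psi_X(s)=a\,\psi_{g(X)}(s')+\operatorname{tr}\varphi_s(X),$$
and Lemma 4 estimates the last term.

For the first term, consider the continuous function $t\mapsto t(1-\hat\psi_{\ell+1}(t)/m')$. It vanishes at 0. By (2), its value at $S_{\ell+1}$ is at least
$$S_{\ell+1}-2S^2/m_L\ge S_\ell-\theta\ge s'.$$
Choose $t$ where it equals $s'$. By Lemma 5,
$$|\hat\psi_{\ell+1}(t)-\psi_{g(X)}(s')|\le3\eta_{\ell+1}+O(d^{7/8}).$$
This completes the induction. Since $C_1^L=d^{o(1)}$, we know $\psi_{X_0}$ on $[0,S]$ within $d^{0.9}$.

### 3.5 Recovering the spectrum

Let $x$ be the sorted spectrum of $X_0$. Output any sorted $\hat x\in[0,T_0]^d$ with sum at most 1 such that $|\sum_ir_s(\hat x_i)-\hat\psi_0(s)|\le d^{0.9}$ on $[0,S]$. The vector $x$ is one such choice.

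Write $Sx_i=\tan^2(\omega_i/2)$ with $\omega_i\in[0,\pi)$, and put $z_i=\sin^2(\omega_i/2)$. Define $\hat\omega_i,\hat z_i$ likewise. Then $r_{S(1-w)}(x_i)=(1-w)z_i/(1-wz_i)$. Hence
$$D(w)=\sum_{k\ge1}w^{k-1}\sum_i(z_i^k-\hat z_i^k)$$
is bounded by $4d^{0.9}$ on $[0,1/2]$, and by $8d$ on $|w|\le3/4$. By the two-constants theorem, $|D|\le8d^{1-c}$ on $|w|\le1/2$.

As a polynomial in $z$, $\cos k\omega$ has coefficients of absolute sum at most $6^k$. By Cauchy's estimate there is an integer $r\asymp\log d$ such that
$$\Big|\sum_i(\cos k\omega_i-\cos k\hat\omega_i)\Big|\le8\cdot12^kd^{1-c}\le d^{1-c/2}\qquad(k\le3r).\tag5$$

By Kantorovich duality, $\sum_i|x_i-\hat x_i|=\sum_i(h(x_i)-h(\hat x_i))$ for some 1-Lipschitz $h$ with $h(0)=0$. Let $\Phi(\omega)=h(\min\{T_0,\tan^2(\omega/2)/S\})$. This function is even and periodic, with $|\Phi|\le T_0$ and
$$|\Phi'(\omega)|\le C(|\omega|+\Gamma\omega^2)/S,\qquad\Gamma=(1+ST_0)^{3/2}\le\sqrt{\log d}.$$
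By (1),
$$|\Phi-\Phi*J_r|(\omega)\le\frac CS\Big(\frac{|\omega|}r+\frac1{r^2}+\frac{\Gamma\omega^2}r\Big).$$
Since $\sum_i\omega_i^2\le4S$, these errors sum over the $\omega_i$ to at most
$$C\Big(\frac{\sqrt{d/S}}r+\frac d{Sr^2}+\frac\Gamma r\Big)=O(\varepsilon),$$
by (2). The same holds for the $\hat\omega_i$. By (5), the sums of $\Phi*J_r$ over the two lists differ by at most $CT_0rd^{1-c/2}=o(\varepsilon)$. So $\sum_i|x_i-\hat x_i|=O(\varepsilon)$, which proves Theorem 1(a). ∎

## 4. From Gaussian observations to copies

We now prove the lower bound, and discard the notation of Sections 2 and 3. Equip Hermitian matrices with $\langle A,B\rangle=\operatorname{tr}AB$.

A *Gaussian protocol* for an unknown Hermitian $d\times d$ matrix $X$ observes
$$dy_t=\langle B_t,X\rangle\,dt+dw_t$$
on a bounded time interval, and then accepts or rejects. Here $w$ is a real Brownian motion. The bounded Hermitian queries $B_t$ are chosen predictably from past observations and a random seed. The protocol has *budget* $\sigma^2$ if $\int B_t^2\,dt\preceq\sigma^2I$ always. Put
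$$\rho(X)=\frac1d\Big(I+X-\frac{\operatorname{tr}X}dI\Big).$$

**Lemma 6.** Let $n\ge d^{5/2}$. For every adaptive single-copy test on $n$ copies there is a Gaussian protocol of budget $Cn/d$ with the following property. Uniformly over $X$ with $\rho(X)\succeq I/(2d)$, its acceptance probability on $X$ is within $o(1)$ of that of the test on $\rho(X)$.

*Proof.* Write the current POVM as $d\,A(z)\mu(dz)$, where $\mu$ is a probability measure, each $A(z)$ is a state, and $\int A\,d\mu=I/d$. Put $B(z)=A(z)-I/d$. Then $\|B\|_2\le1$ and $\int B^2d\mu\preceq I/d$. The outcome has law $x(z)\mu(dz)$, where
$$x(z)=1+\langle B(z),X\rangle\in[1/2,d].$$
Querying $B(z)$ and adding unit drift gives a Brownian motion with drift $x=x(z)$.

*A coin of bias $e^{-2x}$.* Started at 0, this motion leaves $(-1,1)$ at $-1$ with probability $q=1/(1+e^{2x})<1/3$. Nacu and Peres [NP, Theorem 1] simulate a $2q$-coin exactly from $q$-coins, with a number of tosses that has exponential tails uniformly in $q\le1/3$. Choose $j\ge1$ with probability $2^{-j}$, and toss $j$ such $2q$-coins. All are heads with probability $\sum_{j\ge1}q^j=e^{-2x}$.

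The mean exit time is at most $2/x$ from any starting point, so its second moment is at most $8/x^2$. By Wald's identities, the whole coin takes a time with second moment $O(x^{-2})$.

*A trial.* Let $a=(nd)^{-2}$. Draw $z\sim\mu$ and run the motion from $a$ until it leaves $(0,1)$. It leaves at 1 with probability
$$\frac{1-e^{-2ax}}{1-e^{-2x}}\le4ax.$$
In that case toss the $e^{-2x}$-coin, and output $z$ on tails. Given $z$, the trial succeeds with probability $1-e^{-2ax}=2ax(1+O(ad))$. Repeat until success. The output law is within $O(ad)$ of $x\,d\mu$, so the total error over $n$ copies is $o(1)$.

*The budget.* By optional stopping, the mean exit time from $(0,1)$ started at $u$ is at most $4u$. By the Markov property, its second moment from $a$ is at most $32a$. So, given $z$, the duration of a trial has first and second moments $O(a)$. The number of trials is geometric with mean at most $1/a$.

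Let $V_j$ be the integral of $B_t^2$ spent on copy $j$. Conditionally on the past, Wald's identities give $\mathbb EV_j\preceq CI/d$ and $\mathbb E\|V_j\|_2^2\le C$. The martingale $\sum_j(V_j-\mathbb E[V_j\mid\text{past}])$ therefore has expected squared Frobenius norm $O(n)$. So $\sum_jV_j\preceq(C+1)(n/d)I$, except with probability $O(d^2/n)$.

Stop and reject when $\|\int B_t^2dt\|$ reaches $(C+2)n/d$, or at time $n^2$. This happens with probability $o(1)$. ∎

## 5. A matrix martingale inequality

Put $\theta=\sqrt{\log\log d}$. The matrix Freedman inequality [T] would give the next bound with $\sqrt{\log d}$ in place of $\theta$. For deterministic integrands, [BBvH] removes the factor altogether. We need adapted integrands.

**Proposition 7.** Let $B_t$ be a bounded predictable Hermitian $d\times d$ process on a bounded interval $[0,\tau]$. Suppose that almost surely
$$\int B_t^2dt\preceq\sigma^2I,\qquad\int\langle B_t,H\rangle^2dt\le\kappa\|H\|_2^2\quad\text{for all Hermitian }H,$$
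where $\kappa\le\sigma^2(\log d)^{10}/d$. Then $M_t=\int_0^tB\,dw$ satisfies
$$(\mathbb E\|M_\tau\|^k)^{1/k}\le C\sigma\theta\qquad(1\le k\le2\log d).$$

*Proof.* Scale so that $\sigma=1$. Put $\Theta=\log d$, $\lambda=20\theta$ and $\zeta=\Theta e^{-\theta\lambda}=(\log d)^{-19}$. Define
$$A_t=M_t-3\theta\int_0^tB_s^2\,ds-\zeta D_t,\qquad D_t=\int_0^tB_sE_sB_s\,ds,\qquad E_t=e^{\theta A_t}.$$
Given the path of $M$, this is a locally Lipschitz differential equation. It does not explode, because $A_t\preceq M_t$. Since $\sup_t\|M_t\|$ has Gaussian tails, all local martingales below are martingales.

In an eigenbasis of $A_t$, with eigenvalues $a_i$, Itô's formula gives $\operatorname{tr}e^{\beta A_t}$ the drift
$$\beta\sum_{i,j}|B_{ij}|^2\left[\frac{e^{\beta a_i}-e^{\beta a_j}}{2(a_i-a_j)}-e^{\beta a_i}\big(3\theta+\zeta e^{\theta a_j}\big)\right].\tag6$$

*Step 1: bounding $A$ from above.* Take $\beta=\Theta$. By symmetry, the first terms in (6) sum to at most
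$$\Theta\sum_{a_i\ge a_j}|B_{ij}|^2e^{\Theta a_i}\min\{\Theta,(a_i-a_j)^{-1}\}.$$
Pairs with $a_i-a_j\ge1$ are absorbed by the term $3\theta$. Pairs with $a_j\ge\lambda$ are absorbed by the term $\zeta e^{\theta a_j}$. All other pairs have $a_i\le\lambda+1$. Hence
$$\mathbb E\operatorname{tr}e^{\Theta A_\tau}\le d+d\,\Theta^2e^{\Theta(\lambda+1)},$$
and by Jensen's inequality $\mathbb E\lambda_{\max}(A_\tau)\le\lambda+3$.

*Step 2: the variation of $E$.* For $\beta=4\theta$, the drift (6) is at most $(8\theta^2-12\theta^2)\operatorname{tr}E^4B^2$. Writing $j_t=\operatorname{tr}(I+E_t^4)B_t^2$, we obtain
$$\mathbb E\operatorname{tr}E_\tau\le2d,\qquad\mathbb E\int j_t\,dt\le2d.\tag7$$
By Duhamel's formula, $dE=E'dw+E''dt$, where
$$E'=\theta\int_0^1E^sBE^{1-s}ds,$$
$$E''=\theta^2\!\iint_{s,u\ge0,\ s+u\le1}\!E^sBE^uBE^{1-s-u}\,ds\,du-\theta\int_0^1E^s(3\theta B^2+\zeta BEB)E^{1-s}ds.$$
The weighted AM–GM inequality in the eigenbasis gives $\|E^sBE^u\|_2^2\le j_t$ whenever $s,u\ge0$ and $s+u\le2$. Every matrix product in $E''$ splits into two such factors. Therefore
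$$\|E'\|_2^2\le\theta^2j_t,\qquad\|E''\|_1\le5\theta^2j_t.\tag8$$

*Step 3: bounding $D$.* Let $\Phi_t(H)=\int_0^tB_sHB_s\,ds$. For unit vectors $u,v$, the second hypothesis gives $\int|u^*B_sv|^2ds\le\kappa$. By Cauchy–Schwarz and the singular value decomposition, $\|\Phi_t(H)\|\le\kappa\|H\|_1$. Integration by parts gives
$$D_\tau=\Phi_\tau(E_\tau)-\int\Phi_t(E_t'')\,dt-\int\Phi_t(E_t')\,dw_t.$$
The 2-smoothness of the Schatten norm of order $\log d$ [BCL] gives $\mathbb E\|\int H_t\,dw_t\|^2\le C\log d\;\mathbb E\int\|H_t\|^2dt$ for predictable $H_t$. Combine this with (7), (8) and $\|E'\|_1\le\sqrt d\,\|E'\|_2$. The result is
$$\mathbb E\|D_\tau\|\le C\kappa d\,\theta^2\sqrt{\log d}\le(\log d)^{11}.$$
So $\mathbb E\lambda_{\max}(M_\tau)\le\lambda+3+3\theta+1$. Applying this also to $-B$, we get $\mathbb E\|M_\tau\|\le C\theta$, on any filtered probability space.

*Step 4: higher moments.* Let $u>0$, let $\mathbb P'\propto e^{u\|M_\tau\|}\mathbb P$, and let $h$ be the relative entropy of $\mathbb P'$ with respect to $\mathbb P$. By Girsanov's theorem under finite entropy [Lé], there is a predictable $v$ such that $w-\int v\,dt$ is a $\mathbb P'$-Brownian motion and $\mathbb E'\int v^2dt\le2h$.

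The hypotheses still hold under $\mathbb P'$, and $\|\int B_tv_t\,dt\|_2^2\le\kappa\int v_t^2dt$. So $\mathbb E'\|M_\tau\|\le C\theta+\sqrt{2\kappa h}$, and
$$\log\mathbb Ee^{u\|M_\tau\|}=u\,\mathbb E'\|M_\tau\|-h\le Cu\theta+\kappa u^2/2.$$
Thus $(\mathbb E\|M_\tau\|^k)^{1/k}\le C\theta+C\sqrt{\kappa k}\le C'\theta$. ∎

## 6. Gaussian protocols see only low moments

Fix a Gaussian protocol of budget $\sigma^2$, and conjugate all its queries by one Haar unitary. Its acceptance probability $p(X)$ is then unitarily invariant. Let $0<\kappa\le\sigma^2(\log d)^{10}/d$. Let $G$ be Hermitian with density proportional to $e^{-\kappa\|G\|_2^2/2}$, and put
$$f(X)=\mathbb E\,p(X+G),\qquad K=\lceil\log d\rceil.$$

**Lemma 8.** For each Hermitian $X$ there are a random $\chi\in\{0,1\}$ and a random complex matrix $Z$ with Gaussian tails such that, for all Hermitian $H$,
$$f(X+H)=\mathbb E[\chi\,e^{\operatorname{tr}ZH}],\qquad\mathbb E\|Z\|^{K+1}\le(C\sigma\theta)^{K+1}.$$

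*Proof.* Run the protocol on $X+G$, and let $\chi$ indicate acceptance. Put
$$S_t=\int_0^tB_s\,(dy_s-\langle B_s,X\rangle ds),\qquad Q_t=\int_0^tB_s\langle B_s,\cdot\rangle\,ds.$$
Here $Q_t$ is an operator on Hermitian matrices. We omit the subscript at the final time.

The likelihood of the parameter $X+H$ relative to $X$ is $\exp(\langle S,H\rangle-\frac12\langle H,QH\rangle)$. Integrating out $G$ gives
$$f(X+H)=\mathbb E\big[\chi\,e^{\langle M,H\rangle-\frac12\langle H,\tilde QH\rangle}\big],\qquad M_t=\kappa(\kappa+Q_t)^{-1}S_t,\quad\tilde Q=\kappa Q(\kappa+Q)^{-1}.$$

The posterior mean of $G$ at time $t$ is $M_t/\kappa$. So, as in the Kalman–Bucy filter, $d\tilde w=dy-\langle B_t,X+M_t/\kappa\rangle dt$ defines a Brownian motion in the observer's filtration. Differentiating $M_t$ and $(\kappa+Q_t)^{-1}$ gives
$$dM_t=\tilde B_t\,d\tilde w_t,\qquad\int\tilde B_t\langle\tilde B_t,\cdot\rangle dt=\tilde Q,\qquad\text{where }\tilde B_t=\kappa(\kappa+Q_t)^{-1}B_t.$$

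We have $\tilde Q\preceq\kappa$ and $\tilde Q\preceq Q$. For a vector $v$, the quantity $v^*(\int B_t^2dt)v=\sum_j\int|e_j^*B_tv|^2dt$ is a sum of values of the quadratic form $Q$. Hence $\int\tilde B_t^2dt\preceq\int B_t^2dt\preceq\sigma^2I$.

Let $M'=\int\tilde B\,dw'$ for an independent Brownian motion $w'$. Given the observations, $M'$ is centred Gaussian with covariance $\tilde Q$. So $Z=M+iM'$ gives the required identity. Proposition 7 applies to both $M$ and $M'$. ∎

In particular, $f$ extends to an entire function on complex matrices. By analytic continuation, it is invariant under conjugation by every invertible matrix. Let $F(x)=f(\operatorname{diag}x)$.

**Lemma 9.** If $x\in[0,\delta]^d$ has at least $K$ distinct entries, there is a polynomial $q$ of degree less than $K$ such that
$$|\partial_iF(x)-q(x_i)|\le(4\delta/d)^K(C\sigma\theta)^{K+1}\qquad\text{for all }i.$$

*Proof.* First suppose that all entries are distinct. Take $\chi,Z$ from Lemma 8 at $X=\operatorname{diag}x$. For distinct $i_0,\dots,i_K$, with $i_{K+1}=i_0$, let $H=\sum_{j=0}^Kt_j\,e_{i_{j+1}}e_{i_j}^*$. The characteristic polynomial of the corresponding block of $X+H$ is
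$$\prod_j(z-x_{i_j})-t_0\cdots t_K.$$
So the eigenvalues depend only on the product $t_0\cdots t_K$. To first order, $x_{i_j}$ moves by $t_0\cdots t_K/\prod_{l\ne j}(x_{i_j}-x_{i_l})$. Taking the coefficient of $t_0\cdots t_K$ in Lemma 8 gives
$$\sum_{j=0}^K\frac{\partial_{i_j}F(x)}{\prod_{l\ne j}(x_{i_j}-x_{i_l})}=\mathbb E[\chi\,Z_{i_0i_1}Z_{i_1i_2}\cdots Z_{i_Ki_0}].$$
The left side is a divided difference.

For a tuple $\mathbf i=(i_1,\dots,i_K)$ of distinct indices, let $q_{\mathbf i}$ be the polynomial of degree less than $K$ that takes the values $\partial_{i_l}F(x)$ at the points $x_{i_l}$. Newton's remainder formula gives
$$\partial_iF(x)-q_{\mathbf i}(x_i)=\prod_{l=1}^K(x_i-x_{i_l})\;\mathbb E[\chi\,Z_{ii_1}Z_{i_1i_2}\cdots Z_{i_Ki}].\tag9$$
This also holds when $i$ belongs to $\mathbf i$, since both sides then vanish.

Let $\Xi$ be diagonal with independent entries $\xi_j=2e^{\sqrt{-1}\,\phi_j}$, where $\phi_j$ has density $(1+\cos\phi)/2\pi$. Then $\mathbb E\xi_j=1$ and $\mathbb E\xi_j^k=0$ for $k\ge2$. Let $D=x_iI-X$. The sum of (9) over all $\mathbf i$ equals
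$$\mathbb E\big[\chi\,((ZD\Xi)^KZ)_{ii}\big],$$
because averaging over $\Xi$ removes the tuples with a repeated index. Its modulus is at most $(2\delta)^K\,\mathbb E\|Z\|^{K+1}$. There are at least $(d/2)^K$ tuples, so the average $q$ of the $q_{\mathbf i}$ works.

The general case follows by approximation. The approximating polynomials stay bounded at $K$ separated points, so a subsequence converges. ∎

## 7. Proof of Theorem 1(b)

**Lemma 10.** There are constants $c_2,C_2>0$ such that for every integer $1\le r\le K$ there is a Lipschitz path $y:[0,1]\to[0,1]^d$, of $\ell^1$-length at most $d^2$, with the following properties.

1. Each $y(t)$ has at least $K$ distinct entries, and $\sum_iy_i(t)^k$ is constant in $t$ for $k\le K$.
2. $\frac1d\sum_iy_i(t)\le C_2/r^2$.
3. The sorted versions of $y(0)$ and $y(1)$ are at $\ell^1$ distance at least $c_2d/(rK)$.

*Proof.* We use the coordinate $y=\sin^2(\omega/2)$, $\omega\in[0,\pi]$. The polynomials of degree at most $K$ in $y$ are spanned by $\cos k\omega$, $k\le K$.

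*A path of measures.* Let $N=C_0K$ for a large integer constant $C_0$, and put
$$\mu_t(d\omega)=2\big(1+(2t-1)\cos N\omega\big)J_r(\omega)\,d\omega.$$
These are probability measures, and $\int\cos k\omega\,d\mu_t$ does not depend on $t$ for $k\le K$. By (1), $\int y\,d\mu_t\le C/r^2$.

For $\omega\le1/r$, integrate by parts twice and use Bernstein's inequality for $J_r$. The distribution functions of $\mu_1$ and $\mu_0$ differ by
$$4\int_0^\omega\cos(Nu)J_r(u)\,du=\frac{4\sin(N\omega)J_r(\omega)}N+O\Big(\frac{r^2}{N^2}\Big).$$
Integrate the absolute value against $dy=\frac12\sin\omega\,d\omega$ over $[1/(2r),1/r]$. For large $C_0$, this shows that the two laws of $y$ are at Wasserstein distance at least $c/(rK)$.

*Discretization.* Let $m'=\lceil\sqrt d\rceil$ and $m=d-Km'$. For $i\le m$, let $\omega_i(t)$ be the $(i-\frac12)/m$ quantile of $\mu_t$. It is continuous and monotone in $t$, because the distribution function is strictly increasing in $\omega$ and affine in $t$. Put
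$$e_k(t)=\frac1k\sum_{i\le m}\big(\cos k\omega_i(t)-\cos k\omega_i(0)\big),\qquad1\le k\le K.$$
A sum over these quantiles differs from $m$ times the integral by at most the total variation of the integrand. Hence $|e_k(t)|\le4$.

*Correction.* Define $\Psi:\mathbb R^K\to\mathbb R^K$ by $\Psi_k(\phi)=\frac1k\sum_j\cos k\phi_j$. At $\phi_j^\circ=\pi j/(K+1)$, its Jacobian is $\sqrt{(K+1)/2}$ times an orthogonal matrix. Within Euclidean distance $K^{-2}$ of $\phi^\circ$, the Jacobian changes by at most $K^{-1/2}$ in norm. By the contraction principle, $\Psi$ has a 1-Lipschitz inverse on the ball of radius $K^{-2}$ about $\Psi(\phi^\circ)$. Set
$$\phi(t)=\Psi^{-1}\big(\Psi(\phi^\circ)-e(t)/m'\big).$$

Let $y(t)$ correspond to the angles $\omega_i(t)$, together with $m'$ copies of each $\phi_j(t)$. Property 1 holds by construction. The length is $O(Kd)$, and we reparametrize by arc length. The empirical measure of $y(t)$ is within Wasserstein distance $O(K/\sqrt d)=o(K^{-2})$ of the law of $y$ under $\mu_t$. This gives properties 2 and 3. ∎

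Now set
$$r=\lceil32C_2\varepsilon K/c_2\rceil,\qquad\delta=8\varepsilon rK/c_2,\qquad X(t)=\delta\operatorname{diag}y(t).$$
For small $\varepsilon_0$ we have $r\le K$. Also $\delta\asymp\max\{\varepsilon K,(\varepsilon K)^2\}$, so $d^3/\delta^2\asymp R(d,\varepsilon)$.

Property 2 gives $\rho(X(t))\succeq\frac3{4d}I$. By properties 1 and 3, the spectra of $\rho(X(0))$ and $\rho(X(1))$ are at total variation distance at least $4\varepsilon$.

Suppose an $\varepsilon$-accurate estimator uses at most $n=\lfloor c_3d^3/(\delta\theta)^2\rfloor$ copies, where $c_3$ is a small constant. Since $\delta=O(K^2)$, we have $n\ge d^{5/2}$. Turn the estimator into a test that accepts when the estimate is within $2\varepsilon$ of the spectrum of $\rho(X(1))$. Lemma 6 gives a Gaussian protocol with budget $\sigma^2=Cn/d$.

Take $\kappa=100d/\varepsilon^2$. Since $\delta/\varepsilon=O(K^2)$,
$$\kappa d/\sigma^2=O(K^4\theta^2/c_3)\le(\log d)^{10},$$
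so Section 6 applies.

W.h.p. $\|G\|\le3\sqrt{d/\kappa}=0.3\varepsilon$. In that case, adding $G$ keeps the state above $I/(2d)$ and moves its spectrum by at most $0.3\varepsilon$ in total variation. Unitary conjugation affects neither fact. Therefore
$$f(X(1))-f(X(0))\ge\tfrac13-o(1).\tag{10}$$

On the other hand, along $x(t)=\delta y(t)$, property 1 gives $\sum_iq(x_i)\dot x_i=0$ for every polynomial $q$ of degree less than $K$. Integrating Lemma 9 along the path,
$$|f(X(1))-f(X(0))|\le\delta d^2\Big(\frac{4\delta}d\Big)^K(C\sigma\theta)^{K+1}\le d^3\,(C'\sqrt{c_3})^{K+1}\le\frac1d$$
for small enough $c_3$. This contradicts (10). Hence $\mathcal N(d,\varepsilon)>n\ge c\,R(d,\varepsilon)/\log\log d$. ∎
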